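\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[leqno]{amsmath}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\ff{\mathfrak{f}}
\newcommand\ov{\overline{v}}
\newcommand\tY{\widetilde{Y}}
\newcommand\GL{\mathrm{GL}}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Tor{Tor}
\DeclareMathOperator\Coker{Coker}
\DeclareMathOperator\curv{curv}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\parindent=0pt\parskip=4pt

\begin{abstract}
We determine, up to a scalar factor, which periodic sequences are Betti
sequences over commutative artinian local rings, and we do the same for
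a large class of exponentially growing recurrent sequences. The only
restrictions come from alternating sums. It follows that the curvatures
of modules over local rings are dense in $[1,\infty)$.
\end{abstract}

\title{The shape of an infinite free resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $M$ be a finitely generated module over a commutative noetherian
local ring. The ranks $\beta_n(M)$ in a minimal free resolution form the
\emph{Betti sequence} of $M$, and $\curv M=\limsup\beta_n(M)^{1/n}$ is
its \emph{curvature}. We ask which sequences and which curvatures occur.
Berkesch, Erman, Kummini and Sam \cite{BEKS} proposed to study the first
question up to a scalar factor. They answered it for regular rings and,
asymptotically, for hypersurfaces. For general rings much less is known,
see Avramov's survey \cite[Section 4]{Av}. Throughout, $k$ is an
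algebraically closed field of arbitrary characteristic.

In the periodic case, a necessary condition is suggested by
the cutting technique of Barot, Kussin and Lenzing
\cite{BKL}. They cut a periodic long exact sequence after one period and
compare its two ends. This produces alternating sums, which behave
differently for even and odd periods. They then show, in many cases, that
these sums detect the whole Grothendieck group of an orbit category,
given as the cokernel of $1+\Phi$. For a free resolution, additivity of
multiplicity gives the
following well-known restriction.

\begin{Proposition}\label{prop:cut}
Let $M$ be a module of infinite projective dimension over a
Cohen--Macaulay local ring. There are rational numbers $r_n$ and
$\varepsilon>0$ such that, for $n\gg0$,
$$
\beta_n(M)=r_n+r_{n+1}\quad\text{and}\quad r_n\geq\varepsilon\beta_n(M).
$$
In particular $\sum_{i=0}^{2j}(-1)^i\beta_{n+i}(M)>0$ for $n\gg0$ and
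$j\geq0$.
\end{Proposition}

We show that, for the sequences considered here, there is no other
restriction. A \emph{tail} of $(b_n)_{n\ge0}$ is a sequence
$(b_{m+n})_{n\geq0}$. Our first main result settles the periodic case.

\begin{Theorem}\label{thm:periodic}
For a sequence $b$ of positive integers with $b_{n+q}=b_n$ the following
are equivalent.
\begin{itemize}
\item[(i)] $b$ is proportional to a tail of a Betti sequence over a
Cohen--Macaulay local ring.
\item[(ii)] $b$ is proportional to the Betti sequence of a module $M$
with $\Omega^qM\simeq M$ over an artinian Gorenstein local $k$-algebra.
\item[(iii)] $b_n-b_{n+1}+\dots+b_{n+2j}>0$ for all $n,j\geq0$.
\end{itemize}
\end{Theorem}

For $q=3$ condition (iii) consists of the strict triangle inequalities.
For $q=4$ it says $b_0+b_2=b_1+b_3$.

We call a sequence $b$ of positive integers \emph{simply recurrent} if
$\sum b_nt^n$ is a rational function with exactly one pole $1/\gamma$ on
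the positive real axis, and if all poles of modulus $1/\gamma$ are simple
and of the form $\zeta/\gamma$ with $\zeta$ a root of unity. By
Pringsheim's theorem $1/\gamma$ is then the radius of convergence.
Sequences with $b_{n+q}=ab_n$ are examples. Our second main result is
proved in Section \ref{sec:ring}.

\begin{Theorem}\label{thm:recurrent}
For a simply recurrent sequence $b$ the following are equivalent.
\begin{itemize}
\item[(i)] A tail of $b$ is proportional to a Betti sequence over a
Cohen--Macaulay local ring.
\item[(ii)] A tail of $b$ is proportional to a Betti sequence over an
artinian local $k$-algebra.
\item[(iii)] There are real numbers $r_n$ and $\varepsilon>0$ with
$b_n=r_n+r_{n+1}$ and $r_n\geq\varepsilon b_n$ for $n\gg0$.
\end{itemize}
\end{Theorem}

\begin{Corollary}\label{cor:curv}
The following hold over suitable artinian local $k$-algebras.
\begin{itemize}
\item[(i)] For all integers $a,q\geq1$ there is a module $M\neq0$ with
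$\Omega^qM\simeq M^a$, and hence with $\curv M=a^{1/q}$. Thus curvatures
are dense in $[1,\infty)$. In particular there is no gap above $1$.
\item[(ii)] A real algebraic integer $\gamma>1$ is a curvature if all its
other conjugates have smaller modulus and none of them is a positive real
number.
\end{itemize}
\end{Corollary}

Earlier work pointed to much stronger restrictions. Ramras \cite{Ra}
asked whether bounded Betti sequences are eventually constant, and
Avramov \cite[4.3.3]{Av} whether all Betti sequences are eventually
non-decreasing. Positive results for special rings are due to Eisenbud
\cite{Ei}, Lescot \cite{Le}, Sun \cite{Su} and Beck \cite{Be}, among
others. The modules of arbitrary period found by Gasharov and Peeva
\cite{GP} have constant Betti numbers. Theorem \ref{thm:periodic} says
exactly how far a periodic Betti sequence can be from constant. Kimura
\cite{Kim} recently bounded $\beta_{n+1}/\beta_n$ from above and below
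over any given local ring. Since the period $(L,L,1)$ satisfies (iii) for
every $L$, no positive lower bound holds for all rings, even
asymptotically. We know of no earlier result deciding whether curvatures
accumulate at $1$. Recurrent sequences which are not simply recurrent are
not classified here.

If $D(t)$ is the recurrence, then the cokernel $\QQ[t]/(D)$ is
analogous to the cokernel in \cite{BKL}. We construct a ring with three
layers whose alternating sum vanishes there, and we realize this
numerical cancellation by an exact sequence. Section \ref{sec:operators}
provides the necessary linear maps, using \cite{BEKS} and the invariant
theory of \cite{King,DW}. Section \ref{sec:ring} builds the ring. It
borrows the Steinberg commutator relations between matrix units and
Higman's linearization trick \cite{Hi}. The Gorenstein property, and with
it Theorem \ref{thm:periodic}, is obtained in the final section.

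\section{Notations and definitions}

\subsection*{Syzygies}
Modules are finitely generated, and $\Omega^nM$ is the $n$-th syzygy in a
minimal free resolution. We write $V^*$ for the $k$-dual of $V$, and
$R\ltimes Y$ for the trivial extension of a ring $R$ by a module $Y$.
Graded tensor products follow the Koszul sign rule.

\subsection*{Proof of Proposition \ref{prop:cut}}
Let $R$ be the ring. For $n\geq\dim R$ the module $\Omega^nM$ is maximal
Cohen--Macaulay. On such modules the multiplicity $e$ is additive and is
at least the number of generators. Put $r_n=e(\Omega^nM)/e(R)$ and
$\varepsilon=1/e(R)$. The alternating sum in the statement equals
$r_n+r_{n+2j+1}$. \qed

\subsection*{Recurrences}
Polynomials act on sequences by $(tv)_n=v_{n-1}$. Equations between
sequences are understood for $n\gg0$. We call $D\in\ZZ[t]$
\emph{admissible} if $D(0)=1$ and there are $\gamma\geq1$ and $q\geq1$
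with the following properties: $1/\gamma$ is the only positive root of
$D$, no root has smaller modulus, and the roots of modulus $1/\gamma$ are
simple and satisfy $(\gamma t)^q=1$. An example is $1-at^q$.

Fix such $D$, $\gamma$ and $q$. If $Dv=0$, then
$v_n=\ov_n+o(\gamma^n)$, where $D\ov=0$ and
$(\gamma^{-n}\ov_n)_{n\in\ZZ}$ is $q$-periodic. We call $v$ a
\emph{$D$-sequence} if it is integral, $Dv=0$, and $\ov_n>0$ for all $n$.

\begin{Lemma}\label{lem:matrix}
For a $D$-sequence $v$ there are $D$-sequences $v^1=v,v^2,\dots,v^\kappa$,
a multiple $p$ of $q$ and integers $a_{\alpha\beta}\geq0$ with
\begin{equation}\label{eq:matrix}
v^\alpha_{n+p}=\sum_\beta a_{\alpha\beta}v^\beta_n .
\end{equation}
Here $p$ may be replaced by any multiple. For $D=1-at^q$ we may take
$\kappa=1$.
\end{Lemma}

\begin{proof}
The element $\sigma=t^{-q}$ of $\QQ[t]/(D)$ is integral over $\ZZ$, so
$\ZZ[\sigma]$ is a lattice. On $\ZZ[\sigma]\otimes\RR$, multiplication by
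$\sigma$ has the simple eigenvalue $\gamma^q$, and its other eigenvalues
have smaller modulus. Hence $\gamma^{-qm}\sigma^mg$ tends to
$g(1/\gamma)g_\infty$ for a fixed eigenvector $g_\infty$ with
$g_\infty(1/\gamma)=1$.

Choose a rational polyhedral cone which contains $1$, has $g_\infty$ in
its interior, and whose non-zero elements satisfy $g(1/\gamma)>0$. For
large $m$ it is stable under $\sigma^m$. By Gordan's lemma the monoid of
its lattice points has finitely many non-zero generators
$g_1=1,\dots,g_\kappa$. Put $v^\alpha=g_\alpha v$ and $p=qm$. The last
two assertions are clear.
\end{proof}

\subsection*{Koszul homology}
Let $Q=k[x_1,\dots,x_c]$, and let $K$ be the Koszul dg algebra on
$x_1,\dots,x_c$, with differential $\partial$. All $Q$-modules of finite
length are supported at the origin. For such a module $X$ we put
$$
H(X)=H(K\otimes_QX)=\Tor^Q(k,X),\qquad P_X=\sum_i\dim H_i(X)\,t^i .
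$$
A class $\eta\in H_j(\Hom_Q(X,Y))$ gives maps $H_i(X)\to H_{i+j}(Y)$ by
multiplication. A class $\delta\in\Ext^1_Q(X,Y)$ gives connecting maps
$H_i(X)\to H_{i-1}(Y)$, which depend linearly on $\delta$.

Let $I=Q/\ff$ with $\ff=(x_1^{\nu_1},\dots,x_c^{\nu_c})$. Then
$P_I=(1+t)^c$. We fix a generator $\omega$ of $H_c(I)$.

\begin{Lemma}\label{lem:koszul}
Let $X$ be an $I$-module.
\begin{itemize}
\item[(a)] Each element of $H(X)$ is $\eta\cdot1$ for some
$\eta\in H(\Hom_Q(I,X))$.
\item[(b)] For each linear form $\varphi$ on $H_i(X)$ there is
$\eta\in H_{c-i}(\Hom_Q(X,I))$ with $\eta z=\varphi(z)\omega$ for all
$z\in H_i(X)$.
\item[(c)] Some product of connecting maps from $\Ext^1_Q(I,I)$ sends
$\omega$ to a non-zero element of $H_0(I)$.
\end{itemize}
\end{Lemma}

\begin{proof}
Part (a) is clear. For (b) choose a linear form on $I$ which is non-zero
on the socle. Since $I$ is self-injective, the pairing
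$$
(K_{c-i}\otimes\Hom_Q(X,I))\times(K_i\otimes X)\to K_c\otimes I\to k
$$
is perfect. The differentials are adjoint up to sign, so it is perfect on
homology. For (c) use, one variable at a time, the self-extension
$k[x]/(x^{2\nu})$ of $k[x]/(x^\nu)$. Its connecting map $H_1\to H_0$ is
bijective.
\end{proof}

\subsection*{Three known results}
We quote (a) from \cite[Theorem 1.1]{BEKS}. Part (b) combines King's
criterion \cite{King} with the description of semi-invariants in
\cite[Theorem 1]{DW}, for a generalized Kronecker quiver. Part (c) is
P\'olya's theorem \cite[2.24]{HLP}.

\begin{Proposition}\label{prop:known}
\begin{itemize}
\item[(a)] If $\rho\in\QQ[t]$ has degree $c-1$ and all its $c$
coefficients are positive, then $(1+t)\rho$ is proportional to $P_X$ for
a $Q$-module $X\ne0$ of finite length.
\item[(b)] Let $T,T'$ be vector spaces of the same finite dimension. Let
$\cA\subseteq\Hom_k(T,T')$ be a subspace with $\dim\cA Y\geq\dim Y$ for
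all subspaces $Y\subseteq T$. Then $\cA\otimes M_l(k)$ contains a
bijective map for some $l\geq1$.
\item[(c)] If $f\in\RR[t]$ is positive on $[0,\infty)$, then all
coefficients of $(1+t)^mf$ are positive for $m\gg0$. \qed
\end{itemize}
\end{Proposition}

\section{Operators on Koszul homology}\label{sec:operators}

Given vector spaces $V_m$, we put
$$
T_n(X)=\bigoplus_{i=0}^cH_i(X)\otimes V_{n-i}.
$$
Let $\cA_n(X,Y)\subseteq\Hom_k(T_n(X),T_{n-1}(Y))$ be the span of the
following maps:
\begin{itemize}
\item $\delta\otimes1$, for $\delta\in\Ext^1_Q(X,Y)$;
\item the maps which equal $\eta\otimes g$ on one summand
$H_i(X)\otimes V_{n-i}$ and vanish on the others, where
$\eta\in H_j(\Hom_Q(X,Y))$ and $g\colon V_{n-i}\to V_{n-1-i-j}$ is linear.
\end{itemize}

\begin{Proposition}\label{prop:operators}
Let $v^1,\dots,v^\kappa$ be $D$-sequences. There exist $c\geq\deg D$, a
ring $I=Q/\ff$ as above, $I$-modules $U_*$ and $W_*$, each with a chosen
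direct summand $I$, and an integer $n_0$ with the following properties.
\begin{itemize}
\item[(i)] For all $I$-modules $U,W$ there are $I$-modules $U',W'$ with
$$
P_I-tP_{U\oplus U'}+t^2P_{W\oplus W'}\equiv0\pmod D .
$$
\item[(ii)] Let $n\geq n_0$, and let $\dim V_m=v^\alpha_m$ for some
$\alpha$. For all sufficiently divisible $l$ the space
$\cA=\cA_n(U_*^l,W_*^l)$ contains a bijective map. If $A\in\cA$ is
bijective, then no proper subspace of $T_{n-1}(W_*^l)$ both contains
$H_c(I)\otimes V_{n-1-c}$ and is stable under $\cA A^{-1}$.
\end{itemize}
\end{Proposition}

We first choose the modules and establish an inequality.

\subsection*{Choice of the modules}
The real polynomial $D/(1-\gamma t)$ is positive on $[0,\infty)$. By
Proposition \ref{prop:known}(c) it has a multiple $\rho$ with positive
coefficients and of degree $d-1$, where $d=2h$ and $h\geq\deg D$. Let
$Q'=k[x_1,\dots,x_d]$. A prime on $H$ or $P$ refers to $Q'$.

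The polynomial $(1+t)\rho$ lies in the open cone described in Proposition
\ref{prop:known}(a). We may therefore write it as a finite sum
\begin{equation}\label{eq:real}
(1+t)\rho=\sum_{i\ge0}u_iP'_{X_i},\qquad u_i\in\RR_{>0}.
\end{equation}
Here the $X_i$ have finite length, the $P'_{X_i}$ span
$(1+t)\QQ[t]_{<d}$, and $X_0=Q'/(x_1^\nu,\dots,x_d^\nu)$. Since
$P'_{X_0}$ does not depend on $\nu$, we may take $\nu\geq2$ so large that
all $X_i$ are $X_0$-modules.

Put $H'=\bigoplus_{i,e}H'_e(X_i)$. A subspace $Y\subseteq H'$ is
\emph{homogeneous} if it is the sum of subspaces
$Y_{i,e}\subseteq H'_e(X_i)$. Let $\cO$ be the set of operators on $H'$
given by the classes in the groups $H'_j(\Hom(X_i,X_{i'}))$ and
$\Ext^1_{Q'}(X_i,X_{i'})$. By Lemma \ref{lem:koszul}, the only
homogeneous subspaces stable under $\cO$ are $0$ and $H'$.

\subsection*{An inequality}
Fix $N\geq1$. A \emph{system} consists of homogeneous subspaces
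$Y_j,Y'_j$ of $H'$, for $0\leq j\leq N$, such that
\begin{equation}\label{eq:system}
Y_0+\dots+Y_{j+1}\subseteq Y'_j\quad\text{and}\quad\cO Y_j\subseteq Y'_j ,
\end{equation}
where $Y_{N+1}=0$. It is \emph{proper} unless $Y_0,\dots,Y_N$ are all $0$
or all $H'$. Its \emph{excess} with respect to vectors $u,w$, a sequence
$v$ and an integer $n$ is
$$
\sum_{i,e,j}\binom Nj\Bigl(w_i\,v_{n-1-e-j}\dim(Y'_j)_{i,e}
-u_i\,v_{n-e-j}\dim(Y_j)_{i,e}\Bigr).
$$

\begin{Lemma}\label{lem:excess}
Let $u$ be as in \eqref{eq:real}. If $N$ is large, every proper system
has positive excess with respect to $(u,\gamma u,\ov^\alpha,n)$, for all
$\alpha$ and $n$.
\end{Lemma}

\begin{proof}
Put $\pi_j=\binom Nj\gamma^{-j}$ and $\Delta_j=\pi_{j-1}-\pi_j$, and let
$$
m_j(Y)=\gamma^{j-n}\sum_{i,e}u_i\,\ov^\alpha_{n-e-j}\dim Y_{i,e}.
$$
This is $q$-periodic in $j$ and in $n$, and it does not depend on $N$. In
particular there is a constant $\mu>0$ with $m_j(Y')-m_j(Y)\geq\mu$
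whenever $Y\subsetneq Y'$. The sequence $(1+t)\rho\,\ov^\alpha$ is killed
by $1-\gamma t$. Hence $m_j(H')$ does not depend on $j$.

Let $j_0=\lfloor(N+1)/(1+\gamma)\rfloor$. Since
$\pi_j/\pi_{j-1}=(N+1-j)/(\gamma j)$, we have $\Delta_j<0$ for
$0\leq j<j_0$ and $\Delta_j>0$ for $j_0<j\leq N+1$. The largest $\pi_j$
is $\pi_{j_0}$, and for large $N$ the same formula gives
\begin{equation}\label{eq:middle}
\pi_{j_0+1}\geq\Delta_{j_0+2}\geq\frac{\pi_{j_0+1}}{N+1}
\geq\frac{(1+1/\gamma)^N}{2(N+1)^2}.
\end{equation}
Put $\tY_j=Y_0+\dots+Y_j$ and $Z=\tY_{j_0}$. The excess, divided by
$\gamma^n$, equals
\begin{align*}
&\sum_j\pi_{j-1}\bigl(m_j(Y'_{j-1})-m_j(\tY_j)\bigr)
+\sum_j\pi_j\bigl(m_j(\tY_j)-m_j(Y_j)\bigr)\\
&\qquad+\sum_j\Delta_j\bigl(m_j(\tY_j)-m_j(Z)\bigr)+\sum_j\Delta_jm_j(Z),
\end{align*}
where $0\leq j\leq N+1$. Every term of the first three sums is
non-negative.

If $Z=0$ or $Z=H'$, the last sum vanishes because $\sum\Delta_j=0$. The
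second and third sums vanish only if $Y_j=Z$ for $0\le j\leq N$. This is
excluded for a proper system.

Otherwise $\cO Z\not\subseteq Z$. Put $j=j_0+1$. If $Y_j\neq\tY_j$, the
second sum is at least $\mu\pi_j$. If $Y_j=\tY_j$, then
$Y'_j\supseteq Z+\cO Z\supsetneq Z$. In that case the terms of index
$j+1$ in the first and third sums add up to at least $\mu\Delta_{j+1}$.

To bound the last sum, expand $j\mapsto m_j(Z)$ in the functions
$\zeta^j$ with $\zeta^q=1$. Since
$$
\sum_j\Delta_j\zeta^j=(\zeta-1)(1+\zeta/\gamma)^N,
$$
the last sum is $O(\vartheta^N)$ for some $\vartheta<1+1/\gamma$,
uniformly in all the data. By \eqref{eq:middle} the excess is positive
for large $N$.
\end{proof}

\subsection*{Proof of Proposition \ref{prop:operators}}
Fix $N$ as in Lemma \ref{lem:excess}. Put $c=d+N$ and $I=X_0$, where the
$N$ new variables act as zero. For an $I$-module $X$ we then have
$H(X)=H'(X)\otimes\Lambda$, with $\Lambda$ the exterior algebra on $N$
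generators.

The pairs $(u,w)$ with $\sum u_iP_{X_i}\equiv t\sum w_iP_{X_i}$ modulo
$D$ form a subspace defined over $\QQ$. By \eqref{eq:real} it contains
the pair $(u,\gamma u)$ of the lemma. Systems have only finitely many
dimension types. So the conclusion of the lemma persists for a nearby
rational pair $(u,w)$ in this subspace, with $v^\alpha$ in place of
$\ov^\alpha$, provided $n\geq n_0$ for a suitable $n_0$. We scale this
pair to be integral and put
$$
U_*=\bigoplus_iX_i^{u_i},\qquad W_*=\bigoplus_iX_i^{w_i}.
$$
All multiplicities are positive, and $P_{U_*}\equiv tP_{W_*}$ modulo $D$.

(i)\ \ Let $G$ be the additive submonoid of $\QQ[t]/(D)$ generated by the
elements $-tP_X$ and $t^2P_X$, for all $I$-modules $X$. It suffices to
show that $G$ is a group containing $P_I$. The relation
$-tP_{U_*}+t^2P_{W_*}=0$ shows that the generators coming from the $X_i$
have inverses in $G$. Every $P_X$ is a rational combination of the
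$P_{X_i}$. So a positive multiple of each generator has an inverse, and
$G$ is a group.

Over $k[x,y]$ the modules $k$ and $k[x,y]/(x,y)^2$ have Betti polynomials
$(1+t)^2$ and $(1+t)(1+2t)$. Their $h$-fold tensor products are
$I$-modules, and the polynomials $P_X$ of these products generate the
group $(1+t)^{h+N}\ZZ[t]_{\leq h}$. Now
$$
P_I\equiv(1+t)^{h+N}\bigl((1+t)^h-D\bigr),
$$
and the second factor lies in $t\ZZ[t]_{\leq h}$. Hence $P_I\in G$.

(ii)\ \ For large $n_0$, the source and target of $\cA$ have the same
dimension. The product of the groups $\GL_{lu_i}$, $\GL_{lw_i}$, $\GL_N$
and $\GL(V_m)$ acts on both and normalizes $\cA$. Here $\GL_N$ acts on
the new variables. The source is the direct sum of the pairwise
non-isomorphic simple modules
$$
k^{lu_i}\otimes\Lambda^j\otimes V_{n-e-j},
$$
with multiplicity spaces $H'_e(X_i)$, and similarly for the target. An
invariant subspace $Y$ and its image $\cA Y$ are therefore given by
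homogeneous subspaces $Y_j$ and $Y'_j$ of $H'$.

These form a system. Indeed, multiplication by elements of $\Lambda$
gives $Y_0+\dots+Y_j\subseteq Y_j'$. Consider the self-extension of $X_i$
in which one new variable maps the quotient identically to the submodule.
Its connecting map is a contraction of $\Lambda$, and these contractions
give $Y_{j+1}\subseteq Y'_j$. The classes defined over $Q'$ give
$\cO Y_j\subseteq Y'_j$. Finally, $\dim\cA Y-\dim Y$ is $l$ times the
excess. It is thus positive for every invariant $Y$ other than $0$ and
the whole space.

The function $\dim Y-\dim\cA Y$ on arbitrary subspaces is supermodular.
So there is a unique largest subspace at which it is maximal. That
subspace is invariant, and hence the maximum is $0$. Since
$\cA_n(U_*^l,W_*^l)=\cA_n(U_*,W_*)\otimes M_l(k)$, Proposition
\ref{prop:known}(b) gives the first assertion.

Let $A\in\cA$ be bijective. Call $Y$ \emph{tight} if
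$\dim\cA Y=\dim Y$, or equivalently if $AY$ is stable under $\cA A^{-1}$.
If $Y\neq0$ is tight, then $AY=\cA Y$ contains $H_c(I)\otimes V_{n-1-c}$
by Lemma \ref{lem:koszul}(b). The intersection of all non-zero tight
subspaces is therefore non-zero, tight and invariant. It must be the
whole space, which proves the second assertion. \qed

\section{Construction of the ring}\label{sec:ring}

\subsection*{Periodic operators}
Let $v$ be a $D$-sequence. Choose $v^1,\dots,v^\kappa$ by Lemma
\ref{lem:matrix} and double them, so that their terms are eventually at
least $2$. Apply Proposition \ref{prop:operators} to them. Then choose
$p\geq c+3$ in \eqref{eq:matrix}.

After a shift of indices we may assume that $n_0\leq c-p$, and that the
recurrences and the bound $v^\alpha_m\geq2$ hold from the index $-p$ on.
Replacing $U_*$ and $W_*$ by powers, we may assume that Proposition
\ref{prop:operators}(ii) holds with $l=1$ for all $\alpha$ and
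$c-p<n\leq c$.

Let $\Gamma=k^\kappa$, with primitive idempotents $e_\alpha$. Let $B$ be
a $\Gamma$-bimodule with $\dim e_\beta Be_\alpha=a_{\alpha\beta}$. Choose
right $\Gamma$-modules $V_m$, for $m\geq-p$, with
$$
\dim V_me_\alpha=v^\alpha_m,\qquad V_{m+p}=V_m\otimes_\Gamma B .
$$
Put $V=\bigoplus_{m\geq0}V_m$. For $s\geq0$ let $E_s$ be the space of
$\Gamma$-linear operators $g$ of degree $-s$ on $V$ whose components
$g_m\colon V_{m+s}\to V_m$ satisfy $g_{m+p}=g_m\otimes B$. Then
$E=\bigoplus E_s$ is a graded algebra, and
$$
E_s=\bigoplus_{m\in\ZZ/p}E_s(m),\qquad
E_s(m)=\Hom_\Gamma(V_{m+s},V_m)\ \text{ for }0\leq m<p .
$$
Congruences between indices are modulo $p$. Since all $V_me_\alpha$ are
non-zero, we have two rules.
\begin{itemize}
\item[(E1)] $E_s(m)$ kills $V_n$ unless $n\equiv m+s$. If $n\equiv m+s$
and $n\geq s$, its elements have no common kernel on $V_n$, and their
images span $V_{n-s}$.
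\item[(E2)] $E_s(m)E_{s'}(m')$ is zero unless $m'\equiv m+s$. In that
case it spans $E_{s+s'}(m)$.
\end{itemize}

Let $S_1=E_1^*$. Let $S_2$ be the dual of the space of symmetric tensors
$\sum g\otimes g'\in E_1\otimes E_1$ with $\sum gg'=0$. Restriction of
bilinear forms makes $S=k\oplus S_1\oplus S_2$ a commutative algebra.

For $1\leq s\leq c+1$ let $L^s_0=E_s^*$. Let $L^s_1$ be the dual of the
kernel of the graded commutator $E_1\otimes E_s\to E_{s+1}$. Again by
restriction, $L^s=L^s_0\oplus L^s_1$ is an $S$-module.

Let $\iota\in S_1\otimes E_1$ and $\iota_s\in L_0^s\otimes E_s$ be the
identity tensors. We place $S$ and $L^s$ in homological degree zero. By
construction
\begin{equation}\label{eq:iota}
\iota^2=0,\qquad[\iota,\iota_s]=0 .
\end{equation}

\begin{Lemma}\label{lem:steinberg}
For $n\geq1$, multiplication by $\iota$ gives exact sequences
\begin{gather*}
0\to V_{n+1}\to S_1\otimes V_n\to S_2\otimes V_{n-1},\\
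0\to L^s_0\otimes V_n\to L^s_1\otimes V_{n-1}.
\end{gather*}
\end{Lemma}

\begin{proof}
We begin with the second sequence. An element of the kernel is a linear
map $f\colon E_s\to V_n$ such that $gf(g')=\psi([g,g'])$ for all
$g\in E_1$ and $g'\in E_s$, with $\psi$ linear. By (E1), $\psi$ vanishes
on $[E_1(m),E_s]$ unless $m\equiv n-1$. Since $s+1\not\equiv0$, rule (E2)
gives
$$
E_{s+1}(m)=[E_1(m),E_s(m+1)]=[E_1(m+s),E_s(m)].
$$
As $s\not\equiv0$, one of $m$ and $m+s$ is not congruent to $n-1$. Hence
$\psi=0$, and $f=0$ by (E1).

In the first sequence the left map is injective by (E1). An element of
the kernel of the right map is a linear map $f\colon E_1\to V_n$
satisfying
$$
gf(g')+g'f(g)=\psi(gg'+g'g)
$$
for a linear map $\psi$. Take $g\in E_1(n-1)$ and $g'\in E_1(m)$. If
$m\not\equiv n,n-1,n-2$, the identity reads $gf(g')=0$, so $f(g')=0$.

Next let $m\equiv n-1$ or $m\equiv n-2$. Fix bases of $B$ and of
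$V_0,\dots,V_{p-1}$ adapted to the idempotents, and let $g$ and $g'$ be
matrix units. Then $gf(g')=0$ whenever $g$ avoids one particular row. For
$m\equiv n-2$ this holds because then $g'g=0$. For $m\equiv n-1$ it holds
because both products vanish and the images of $g$ and $g'$ meet in zero.
Since all components have dimension at least $2$, these $g$ have no
common kernel on $V_n$. So again $f(g')=0$.

Finally let $m\equiv n$, and write $n=m+jp$ with $0\leq m<p$. Now
$gf(g')=\psi(gg')$. For $\varphi\in\End_\Gamma(V_m)$ we get
$gf(\varphi g')=g\varphi f(g')$. Thus
$$
f\colon\Hom_\Gamma(V_{m+1},V_m)\to V_m\otimes_\Gamma B^{\otimes j}
$$
is $\End_\Gamma(V_m)$-linear. By Morita equivalence it is evaluation at
an element $z$ of $V_{m+1}\otimes_\Gamma B^{\otimes j}=V_{n+1}$.
Therefore $f=\iota z$.
\end{proof}

\subsection*{A ring with three layers}
For $0\leq j\leq c$ let $C_j$ be the cokernel of
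$\Hom_Q(K_{j-1},I)\to\Hom_Q(K_j,I)$. There is a universal cycle
$\zeta_j\in K_j\otimes C_j$: for an $I$-module $X$, every cycle in
$K_j\otimes X$ is the image of $\zeta_j$ under a map $C_j\to X$. Put
$$
R_0=\frac{(Q/\ff^2)\otimes S}{(\ff/\ff^2)\otimes S_2}
\ltimes\bigoplus_{j=0}^cC_j\otimes L^{j+1}.
$$
This ring has a filtration by ideals with successive quotients $I$,
$U_0$ and $W_0$, where
\begin{align*}
U_0&=\ff/\ff^2\ \oplus\ (I\otimes S_1)\ \oplus\
\bigoplus_jC_j\otimes L^{j+1}_0,\\
W_0&=(\ff/\ff^2\otimes S_1)\ \oplus\ (I\otimes S_2)\ \oplus\
\bigoplus_jC_j\otimes L^{j+1}_1 .
\end{align*}
It acts on all three quotients through $I$. The element
$$
y=\iota+\sum_j\zeta_j\otimes\iota_{j+1}\ \in\ K\otimes_QR_0\otimes E
$$
has degree $-1$. It is a cycle, and $y^2=0$ by \eqref{eq:iota}. Hence
$\partial+y$ is a differential on $K\otimes_QX\otimes V$ for every
$R_0$-module $X$. If $R_0$ acts on $X$ through $I$, then $y$ acts as zero
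and the homology is $T(X)$. So the first page of the spectral sequence of
our filtration consists of the complexes
\begin{equation}\label{eq:active}
0\to T_{n+1}(I)\xrightarrow{d}T_n(U_0)\xrightarrow{d}T_{n-1}(W_0).
\end{equation}
Here $d$ is the sum of multiplication by $y$ and the connecting map of
the underlying extension of $Q$-modules.

\begin{Lemma}\label{lem:active}
The sequence \eqref{eq:active} is exact for $n>c$.
\end{Lemma}

\begin{proof}
The component $T(I)\to T(I\otimes S_1)$ is multiplication by $\iota$,
which is injective. Let $z=(z_\ff,z_S,z_L)\in T_n(U_0)$ satisfy $dz=0$.
The component of $dz$ in $T(I\otimes S_2)$ is $\iota z_S$. By Lemma
\ref{lem:steinberg} we may subtract a boundary and assume $z_S=0$. The
remaining components of $dz$ are then $\iota z_\ff$ and $\iota z_L$. So
$z_\ff=0$ by (E1), and $z_L=0$ by Lemma \ref{lem:steinberg}.
\end{proof}

\subsection*{Killing the cokernel}
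For $I$-modules $U$ and $W$ consider the finite-dimensional space
$$
\cP(U,W)=\Ext^1_Q(U,W)\oplus
\bigoplus_j\Hom_Q\bigl(C_j\otimes L_0^{j+1},\Hom_Q(U,W)\bigr).
$$
An element $\theta$ consists of an extension class and, for each $j$, a
cycle in $K_j\otimes\Hom_Q(U,W)\otimes E_{j+1}$. The sum of their actions
is a $\Gamma$-linear map $\theta_n\colon T_n(U)\to T_{n-1}(W)$. It depends
linearly on $\theta$, and $\theta_{n+p}=\theta_n\otimes B$ for $n>c$. We
write $\cP_n(U,W)$ for the space of all $\theta_n$.

Choose $U',W'$ for $U_0,W_0$ by Proposition \ref{prop:operators}(i).

\begin{Lemma}\label{lem:kill}
Let $U=U'\oplus U_*^l$ and $W=W_0\oplus W'\oplus W_*^l$ with $l$ large.
For general $\theta\in\cP(U,W)$ the induced map
$$
\overline\theta_n\colon T_n(U)\to T_{n-1}(W)/dT_n(U_0)
$$
is bijective for all $n>c$.
\end{Lemma}

\begin{proof}
Passing from $n$ to $n+p$ tensors everything with $B$. Bijectivity in one
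degree is an open condition on $\theta$. It therefore suffices to fix $n$
with $c<n\leq c+p$ and to find one suitable $\theta$ for each large $l$.

We first transfer Proposition \ref{prop:operators}(ii) to degree $n$.
Define a space $\cA$ of maps $T_{n-p}(U_*)\to T_{n-p-1}(W_*)$ as in
Section \ref{sec:operators}, using $\Gamma$-linear maps $g$. It restricts
onto $\cA_{n-p}(U_*,W_*)$ in each $\Gamma$-component. So its general
element is bijective. The indices $m$ of the spaces $V_m$ in
$T_{n-p-1}$ are distinct modulo $p$ and satisfy $-p\leq m<p$. Hence each
such $g$ determines an element of $E$, and $A\otimes B\in\cP_n(U_*,W_*)$
for all $A\in\cA$. We obtain a bijective $A\in\cP_n(U_*,W_*)$ such that
$T_n(U_*)$ is spanned by the vectors
\begin{equation}\label{eq:span}
A^{-1}A_rA^{-1}\cdots A_1A^{-1}z',
\end{equation}
where $r\geq0$, $A_i\in\cP_n(U_*,W_*)$ and
$z'\in H_c(I)\otimes V_{n-1-c}$.

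By Lemma \ref{lem:active} and the choice of $U',W'$, the source and
target of $\overline\theta_n$ have the same dimension in each
$\Gamma$-component. Start with $l=0$ and any $\theta$. We show that a
non-zero kernel can be made smaller by increasing $l$.

Choose $z\neq0$ in the kernel and a linear form $\psi\neq0$ on the
cokernel, both belonging to the same $\Gamma$-component. We view $\psi$
as a form on $T_{n-1}(W)$. By Lemma \ref{lem:koszul}(a) and (E1), there
is $A''\in\cP_n(U_*,W)$ with $\psi A''\neq0$. So $\psi A''$ is non-zero
on some vector \eqref{eq:span}, with $z'$ in the same component. By Lemma
\ref{lem:koszul}(b) there is $A'\in\cP_n(U,W_*)$ with $A'z=z'$. Here we
use $0\leq n-1-c<p$, which makes all $\Gamma$-linear maps into
$V_{n-1-c}$ available in $E$. Thus
$$
\Xi=A''A^{-1}A_rA^{-1}\cdots A_1A^{-1}A'
$$
satisfies $\psi\,\Xi z\neq0$.

Add $r+1$ copies of $U_*$ to $U$ and of $W_*$ to $W$, numbered
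$0,\dots,r$. For $\lambda\in k$, extend $\theta$ by the following blocks:
\begin{itemize}
\item $A'$ from $U$ to the $0$-th copy of $W_*$;
\item $A$ from the $i$-th copy of $U_*$ to the $i$-th copy of $W_*$;
\item $A_i$ from the $(i-1)$-st copy of $U_*$ to the $i$-th copy of $W_*$;
\item $\lambda A''$ from the last copy of $U_*$ to $W$.
\end{itemize}
Eliminating the invertible blocks $A$ identifies the new kernel with the
kernel of $\overline\theta_n\pm\lambda\Xi$. Border a maximal non-zero
minor of $\overline\theta_n$ by $z$ and $\psi$. The resulting minor has a
non-zero linear term in $\lambda$. So for general $\lambda$ the kernel
becomes smaller.

After finitely many steps $\overline\theta_n$ is bijective. Further
copies of $U_*$ and $W_*$ can then be added with the block $A$.
\end{proof}

Fix $U$, $W$ and $\theta$ as in the lemma. The extension class in
$\theta$ gives an exact sequence $0\to W\to Y\to U\to0$ of $Q$-modules,
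and $\ff^2Y=0$. We make $Y$ an $R_0$-module. The summands
$C_j\otimes L_0^{j+1}$ act through $\theta$ and the inclusion
$\Hom_Q(U,W)\subseteq\End_Q(Y)$, while $S_1$ and $W_0$ act as zero. Then
$W_0$ is an ideal of $R_0$ which kills $Y$, and it is also a submodule of
$Y$. Hence
$$
R=(R_0\ltimes Y)/\{(w,-w)\mid w\in W_0\}
$$
is a commutative artinian local $k$-algebra containing $R_0$.

\begin{Proposition}\label{prop:exact}
The complex $F=(K\otimes_QR\otimes V,\partial+y)$ is exact in all degrees
greater than $c+1$.
\end{Proposition}

\begin{proof}
The filtration of $R_0$ extends to a filtration of $R$ with quotients
$I$, $U_0\oplus U$ and $W$. The first page of its spectral sequence
consists of the complexes
$$
0\to T_{n+1}(I)\xrightarrow{(d,0)}T_n(U_0)\oplus T_n(U)
\xrightarrow{d+\theta_n}T_{n-1}(W)\to0 .
$$
They are exact for $n>c$ by Lemmas \ref{lem:active} and \ref{lem:kill}.
\end{proof}

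\subsection*{Changing the shape}
The ranks of $Fe_1$ form the sequence $(1+t)^cv^1$. We now remove all but
one of the factors $1+t$.

\begin{Proposition}\label{prop:shape}
Let $r$ be a $D$-sequence. There is a module $M$ over an artinian local
$k$-algebra whose Betti sequence is proportional to a tail of
$(r_n+r_{n+1})$. If $D=1-at^q$, we can achieve $\Omega^qM\simeq M^a$.
\end{Proposition}

\begin{proof}
Let $h=\deg D$ and $\rho_0=1+\varepsilon(t+\dots+t^{h-1})$, with
$\varepsilon>0$ small and rational. In $\QQ[t]/(D)$ the element $\rho_0$
has an inverse close to $1$. So a positive multiple $v$ of $\rho_0^{-1}r$
is a $D$-sequence. Carry out the above construction for $v$.

Let $f=t^h+\dots+t^{c-1}$, and let $\overline f$ be its remainder modulo
$D$. For small rational $\varepsilon'>0$ the polynomial
$\rho=\rho_0+\varepsilon'(f-\overline f)$ has degree $c-1$ and positive
coefficients, and $\rho\equiv\rho_0$ modulo $D$. By Proposition
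\ref{prop:known}(a) there is a module $Z$ of finite length over
$\widehat Q=k[s_1,\dots,s_c]$ with $P_Z$ proportional to $(1+t)\rho$.
Choose $\mu$ with $s_i^\mu Z=0$ for all $i$, and embed $Q$ in
$\widehat Q$ by $x_i=s_i^\mu$. The ring
$\widehat R=\widehat Q\otimes_QR$ is artinian and local.

Now $Z$ is a dg module over $K\otimes_Q\widehat Q$. Choose a semifree
resolution $G'$ of $Z$ which is finitely generated in each degree. Then
$G=G'/(G'_{>c}+\partial G'_{c+1})$ is again a dg module, and it is a
finite projective resolution of $Z$ over $\widehat Q$. Thus
$$
\widehat F=(G\otimes_QR\otimes V,\ \partial+y)
$$
is a complex of finitely generated free $\widehat R$-modules.

Lifting a $k$-basis of $Z$ to $G_0$ gives a morphism
$K\otimes_kZ\to G$ of dg $K$-modules. Both sides are projective
resolutions of $Z$ over $Q$. So the cone has a $Q$-linear contraction
$\chi$. On the cone of the induced map $F\otimes_kZ\to\widehat F$, the
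null-homotopic endomorphism
$$
(\partial+y)\chi+\chi(\partial+y)=1+y\chi+\chi y
$$
is unipotent, because $y$ has coefficients in the maximal ideal of $R$.
Hence $F\otimes_kZ\to\widehat F$ is a homotopy equivalence over $R$. By
Proposition \ref{prop:exact}, $\widehat F$ is exact in high degrees.

On $\widehat F\otimes_{\widehat R}k$ the element $y$ acts as zero, so the
homology is $\Tor^{\widehat Q}(Z,k)\otimes V$. For large $n$ let
$$
M=\Omega\Coker(\widehat F_{n+1}e_1\to\widehat F_ne_1).
$$
Its Betti sequence is a tail of $P_Zv^1$. This is proportional to a tail
of $(1+t)r$, as required.

If $D=1-at^q$, we have $\kappa=1$ and $\dim B=a^l$, where $p=lq$. In high
degrees $\widehat F_{n+p}=\widehat F_n\otimes B$, compatibly with the
differentials. So $\Omega^pM\simeq M^{a^l}$. The module
$$
M'=\bigoplus_{i=0}^{l-1}(\Omega^{iq}M)^{a^{l-1-i}}
$$
satisfies $\Omega^qM'\simeq(M')^a$, and its Betti sequence is
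$la^{l-1}$ times that of $M$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:recurrent}}
Clearly (ii) implies (i), and (i) implies (iii) by Proposition
\ref{prop:cut}. Assume (iii). Since $b_n\geq1$, we may add a small
multiple of $(-1)^n$ to $r_n$ and make $r$ rational. Its denominators are
then bounded. After scaling $b$ and $r$ we may assume that $r$ is
integral.

The series $\sum r_nt^n$ is rational. Apart from possibly $-1$, its poles
are those of $\sum b_nt^n$. Since $0\leq r_n\leq b_n=O(\gamma^n)$, its
poles of modulus $1/\gamma$ are simple. By Fatou's lemma its reduced
denominator $D$, normalized by $D(0)=1$, lies in $\ZZ[t]$. So $D$ is
admissible.

We have $r_n\geq\varepsilon r_{n+1}$. If one $\overline r_n$ vanished,
then all would, and $b_n=o(\gamma^n)$. This is impossible because
$1/\gamma$ is a pole. Hence $r$ is a $D$-sequence, and Proposition
\ref{prop:shape} gives (ii). \qed

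\subsection*{Proof of Corollary \ref{cor:curv}}
Apply Proposition \ref{prop:shape}. For (i) take $D=1-at^q$ and
$r_n=a^{\lfloor n/q\rfloor}$. Density follows since
$\lfloor x^q\rfloor^{1/q}$ tends to $x$ for every $x\geq1$. For (ii) take
$D=\prod(1-\gamma't)$ and $r_n=\sum(\gamma')^n$, where $\gamma'$ runs
through the conjugates of $\gamma$. \qed

\section{Periodic modules over Gorenstein rings}

\subsection*{Duality}
In the periodic case we can make the dual complex exact as well.

\begin{Proposition}\label{prop:gorenstein}
For $D=1-t^q$ the ring in Proposition \ref{prop:shape} can be chosen
Gorenstein.
\end{Proposition}

\begin{proof}
Here $\Gamma=B=k$. We take $p$ even, and we extend $V$, $F$ and
$\widehat F$ periodically to all degrees. Let $V^\sharp$ be the graded
dual of $V$, and let $E^\sharp$ be its algebra of periodic operators. We
apply Proposition \ref{prop:operators} to the dimension sequences of $V$
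and $V^\sharp$ together.

Minus the graded transpose is an isomorphism $E\to E^\sharp$ which
preserves graded commutators. It also preserves the space of symmetric
tensors defining $S_2$. So it identifies $S$, $L^s$, $R_0$ and
$\cP(U,W)$ with the corresponding objects for $V^\sharp$. It takes $y$ to
the corresponding element $y^\sharp$. The modules $U'$ and $W'$ depend
only on $D$, $U_0$ and $W_0$. Therefore a general $\theta$ satisfies
Lemma \ref{lem:kill} for $V$ and $V^\sharp$ at once.

Since the Koszul complex is self-dual, $\Hom_R(F,R)$ is a shift of
$$
(K\otimes_QR\otimes V^\sharp,\ \partial+y^\sharp).
$$
By Proposition \ref{prop:exact} and periodicity, both $F$ and
$\Hom_R(F,R)$ are exact.

We have $\Hom_R(\widehat R,R)\simeq\widehat R$, and $\widehat F$ is
homotopy equivalent over $R$ to a sum of copies of $F$. Hence
$\widehat F$ and $\Hom_{\widehat R}(\widehat F,\widehat R)$ are exact.
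The ring $\widetilde R=\widehat R\ltimes\widehat R^*$ is artinian, local
and Gorenstein, and
$$
\widehat F\otimes_{\widehat R}\widetilde R\simeq
\widehat F\oplus\Hom_{\widehat R}(\widehat F,\widehat R)^*
$$
is exact. This complex is periodic and has the same reduction to $k$ as
$\widehat F$. So the last two paragraphs of the proof of Proposition
\ref{prop:shape} apply to it.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:periodic}}
Clearly (ii) implies (i), and (i) implies (iii) by Proposition
\ref{prop:cut}. Assume (iii). We cut after one period and put
$$
\lambda_n=\sum_{i=0}^{q-1}(-1)^ib_{n+i}.
$$
We claim that $b_n=r_n+r_{n+1}$ for a $q$-periodic sequence $r$ of
positive rational numbers. If $q$ is odd, take $r_n=\lambda_n/2$.

If $q$ is even, the alternating sum of length $mq+1$ starting at $n$
equals $m\lambda_n+b_n$. It is positive for all $m$, so
$\lambda_n\geq0$. Since $\lambda_{n+1}=-\lambda_n$, we get
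$\lambda_n=0$. Hence every rational solution of $b_n=r_n+r_{n+1}$ is
$q$-periodic. By (iii) we have $r_n+r_m>0$ whenever $n$ is even and $m$
is odd. Adding a suitable rational multiple of $(-1)^n$ therefore makes
$r$ positive.

A multiple of $r$ is a $(1-t^q)$-sequence. Proposition
\ref{prop:gorenstein} gives a module $M\simeq\Omega^qM$ over an artinian
Gorenstein local $k$-algebra whose Betti sequence is proportional to a
tail of $b$. A suitable syzygy of $M$ satisfies (ii). \qed

\end{document}
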